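\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Nik}{\mathcal{N}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\amin}{\alpha^{\mathrm{min}}}
\newcommand{\amax}{\alpha^{\mathrm{max}}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{Optimal integrability of densities for stochastic differential equations with anisotropic jumps, and the Kakeya maximal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract:} We determine how singular the density of a solution to $dX=\sigma(X)dZ$ can be, when $\sigma$ is uniformly elliptic and H\"older continuous and $Z$ has $d$ independent symmetric $\alpha$-stable components. The critical Lebesgue exponent is given by the growth rate of the Nikodym maximal operator. In particular, the density belongs to $L^q$ for every $q\geq1$ with
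\[
 q\,(d-1-\alpha)<d
\]
if $d=2$, if $\alpha\geq 3/4$, or if $\sigma$ is smooth and constant near infinity. This range cannot be enlarged. For H\"older coefficients, its validity for all $\alpha$ is \emph{equivalent} to the Kakeya maximal conjecture in $\R^d$. The upper bounds extend to arbitrary spectral measures and to components of different indices. In the plane, for $\sigma$ constant near infinity, we find the optimal range also for different indices.
\end{quote}

\section{Introduction}

In dimension $d\geq2$ consider the equation
\begin{equation}\label{SDE}
 dX(t)=b(X(t))dt+\sigma(X(t-))dZ(t),
\end{equation}
where $\sigma$ is bounded, uniformly elliptic and H\"older continuous, and $Z$ is a pure jump L\'evy process. The law of $X(t)$ is well understood when
\begin{enumerate}
\item[(Z1)] $Z$ is rotationally symmetric and $\alpha$-stable.
\end{enumerate}
In that case the parametrix method produces a bounded density, see \cite{CZ16}. Much less is known for the basic anisotropic noise:
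\begin{enumerate}
\item[(Z2)] $Z_1,\dots,Z_d$ are independent symmetric stable processes with L\'evy measures $|z|^{-1-\alpha_k}dz$, where $\alpha_k\in(0,2)$.
\end{enumerate}
Here the jumps from a point $x$ are confined to $d$ lines, and these lines turn as $x$ varies.

For equal indices, weak uniqueness is due to Bass and Chen \cite{BC06}, and two-sided density bounds for diagonal $\sigma$ are given in \cite{KR18}. Existence of a density for general $\sigma$ follows from the work of Debussche and Fournier \cite{DF13}. It was extended to different indices by Friesen, Jin and R\"udiger \cite{FJR}. Both papers place the density in a Besov space over $L^1$ of small order, hence in $L^q$ for some $q$ close to $1$.

Transition densities were studied further in \cite{KRS,CHZ,KKS,KKR}. It turned out that they can be unbounded when $\alpha+1\leq d$, see \cite[Remark 4.23]{KRS} and \cite[Example 4.2]{KKS}. Boundedness is proved in \cite{KKR} under the extra hypothesis that the jump maps $x\mapsto x+\sigma(x)z$ act uniformly boundedly on $L^1$. Without such a hypothesis, the best bounds known to us correspond to $q<d/(d-\alpha)$ for Lipschitz $\sigma$, see \cite{KRS}. This leaves open how singular the density can really be.

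The following heuristic suggests the answer. A jump made about $\delta^\alpha$ units of time before $t$ is afterwards blurred only at the scale $\delta$. It spreads mass along a tube of radius $\delta$, whose direction is selected by $\sigma$ at the starting point. Such tubes may overlap as they do in Besicovitch and Nikodym sets. The density should therefore lie in $L^q$ as long as the weight $\delta^\alpha$ compensates the largest possible overlap in $L^q$. We prove that this is true, in both directions. We are not aware of an earlier connection between \eqref{SDE} and the Kakeya problem.

Several ingredients are borrowed. Freezing the coefficient on a short final interval goes back to \cite{FP10,DF13}. A time dependent threshold for large jumps is used in \cite{KKS,KKR}. Theorem \ref{THM:CONVERSE}.(a) quantifies the focusing example of \cite{KRS}, and the random translations in Lemma \ref{LEM:CONFIG} are those of Stein \cite{S61}.

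\section{Statement of the results}

\subsection{Assumption on the L\'evy noise}

\begin{enumerate}
\item[(A1)] There is a partition $I_1,\dots,I_m$ of $\{1,\dots,d\}$ such that $Z_{I_1},\dots,Z_{I_m}$ are independent symmetric stable processes with indices in $(0,2)$. No $Z_{I_j}$ is confined to a proper subspace of $\R^{I_j}$.
\end{enumerate}
The spectral measures are arbitrary. Thus (A1) contains (Z1), (Z2) and the block example of \cite{FJR}. Let $\alpha_k$ be the index of the block containing $k$, and let $\amin$ and $\amax$ be the smallest and the largest index. The L\'evy measure of $Z$ has the form
\[
 \nu(A)=\int\Sigma(de)\int_\R\1_A(ze)\,|z|^{-1-\alpha(e)}dz,
\]
where $\Sigma$ is a finite measure on the union of the unit spheres of the spaces $\R^{I_j}$, and $\alpha(e)$ is the index of the block containing $e$.

\subsection{The Nikodym maximal function}

Let $T_\delta(x,e)$ be the $\delta$-neighbourhood of the unit segment with centre $x$ and direction $e$. The Nikodym and Kakeya maximal functions are
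\[
 \Nik_\delta f(x)=\sup_{|e|=1}\frac{1}{|T_\delta|}\int_{T_\delta(x,e)}|f|,\qquad
 \mathcal K_\delta f(e)=\sup_{x\in\R^d}\frac{1}{|T_\delta|}\int_{T_\delta(x,e)}|f|.
\]
For $1\leq p<\infty$ put
\[
 \kappa(p)=\limsup_{\delta\to0}\frac{\log\|\Nik_\delta\|_{L^p\to L^p}}{\log(1/\delta)}.
\]
Testing with balls, and interpolating with $L^\infty$, gives
\begin{equation}\label{KAPPA}
 \kappa(p)\geq\max\Big\{\frac dp-1,0\Big\},\qquad \kappa(1)=d-1,\qquad \kappa(p_1)\leq\frac{p}{p_1}\kappa(p)\ \text{ for }p_1\geq p.
\end{equation}
We use two known results.
\begin{enumerate}
\item[(K1)] Let $1\leq p\leq d$. Then $\kappa(p)=d/p-1$ if and only if $\|\mathcal K_\delta\|_{L^p(\R^d)\to L^p(S^{d-1})}\leq C_\e\delta^{1-d/p-\e}$ for all $\e>0$, see \cite[Theorem 4.10]{T99}.
\item[(K2)] These statements hold for $1\leq p\leq\max\{(d+2)/2,\,(4d+3)/7\}$, see \cite{C77,W95,KT02}.
\end{enumerate}
The \emph{Kakeya maximal conjecture} in $\R^d$ is the bound in (K1) for $p=d$. It thus says that $\kappa(d)=0$, and by interpolation it gives equality in the first part of \eqref{KAPPA} for all $p$. It implies that Besicovitch sets have full dimension, which for $d=3$ is the theorem of Wang and Zahl \cite{WZ25}.

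\subsection{Some notation}

We write $p'$ for the conjugate exponent and $\|\cdot\|_{p\to q}$ for the operator norm from $L^p(\R^d)$ to $L^q(\R^d)$. The constants $c,C>0$ may change at each occurrence. We set
\[
 \gamma=\sum_{k=1}^d\frac1{\alpha_k},\qquad
 q_*(\alpha)=\begin{cases} d/(d-1-\alpha),&\alpha<d-1,\\ \infty,&\alpha\geq d-1.\end{cases}
\]
For $1<p<\infty$ we have $p'<q_*(\alpha)$ exactly when $d/p-1<\alpha$.

Solutions are weak solutions. That is, $Z$ is a L\'evy process for a filtration $(\F_t)$ with the usual conditions, and $X$ is c\`adl\`ag and adapted. The initial law is arbitrary, and neither uniqueness nor the Markov property is used. For $b=0$ solutions exist, since $\sigma$ is bounded and continuous.

\subsection{General case}

The coefficients are subject to the following condition.
\begin{enumerate}
\item[(A2)] There are $K\geq1$ and $\chi\in(0,1]$ with $\amax<(1+\chi)\amin$ such that
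\[
 |\sigma(x)|\leq K,\qquad|\sigma(x)^{-1}|\leq K,\qquad|\sigma(x)-\sigma(y)|\leq K|x-y|^\chi .
\]
The drift is measurable with $|b|\leq K$, and $b=0$ if $\amin\leq1$.
\end{enumerate}
The inequality between the indices is the balance condition of \cite{KKR}, compare \cite{FJR}. It is void for equal indices, and we do not try to weaken it.

\begin{Theorem}\label{THM:MAIN}
Assume (A1) and (A2). Let $1\leq p<\infty$ satisfy $\kappa(p)<\amin$. Then, for each solution to \eqref{SDE} and each $t>0$, the law of $X(t)$ has a density $g_t$ with
\begin{equation}\label{BOUND}
 \|g_t\|_{L^{p'}}\leq C(1\wedge t)^{-\gamma/p}.
\end{equation}
The constant depends only on $p,K,\chi$ and the law of $Z$.
\end{Theorem}

The power of $t$ is optimal, since it is attained by $Z$ itself.

\subsection{Cylindrical case}

For the noise (Z2) the condition on $p$ has a converse.

\begin{Theorem}\label{THM:CONVERSE}
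Let $Z$ be given by (Z2), and let $b=0$ and $X(0)=-3e_2$. In each of the following cases there is a uniformly elliptic $\sigma$, equal to the identity outside a compact set, such that for no $t>0$ the law of $X(t)$ has a density in $L^q_{\mathrm{loc}}$.
\begin{enumerate}
\item[(a)] $\amax<d-1$ and $q=q_*(\amax)$. Here $\sigma$ is smooth.
\item[(b)] $\chi\in(0,1)$, $\amax<(1+\chi)\amin$ and $q=p'$, where $(1-\chi)\kappa(p)>\amax$. Here $\sigma$ is $\chi$-H\"older continuous.
\end{enumerate}
\end{Theorem}

Together the two theorems give the equivalence announced in the abstract.

\begin{Theorem}\label{THM:EQUIV}
Fix $d\geq2$ and $\chi\in(0,1)$. Consider \eqref{SDE} with $b=0$ and noise (Z2), where all indices are equal to $\alpha$. The following are equivalent.
\begin{enumerate}
\item[(i)] The Kakeya maximal conjecture holds in $\R^d$.
\item[(ii)] For all $\alpha\in(0,2)$ and all $\sigma$ satisfying (A2) with this $\chi$, each solution has, for $t>0$, a density in $L^q$ for all $1\leq q<q_*(\alpha)$.
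\item[(iii)] For all such $\alpha$ and $\sigma$, each solution has, for $t>0$, a density in $L^{d/(d-1)}_{\mathrm{loc}}$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Under (i) we have $\kappa(p)=\max\{d/p-1,0\}$, so Theorem \ref{THM:MAIN} gives (ii). Since $q_*(\alpha)>d/(d-1)$, (ii) implies (iii). If (i) fails, then $\kappa(d)>0$. Theorem \ref{THM:CONVERSE}.(b) with $p=d$ and $\alpha<(1-\chi)\kappa(d)$ then contradicts (iii).
\end{proof}

\subsection{Structure of the work}

Section \ref{SEC:SPECIAL} lists the cases in which the optimal range is obtained unconditionally. Section \ref{SEC:TOOL} relates the large jumps to the Nikodym maximal function. The proofs of Theorems \ref{THM:MAIN}, \ref{THM:CONVERSE} and \ref{THM:SPECIAL} occupy Sections \ref{SEC:MAIN}, \ref{SEC:CONVERSE} and \ref{SEC:PROOFSPECIAL}. Two standard bounds for stochastic integrals are recorded in the appendix.

\section{Two special cases}\label{SEC:SPECIAL}

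\subsection{The case of equal indices}

\begin{Corollary}\label{COR:EQUAL}
Assume (A1) and (A2) with all indices equal to $\alpha$, and put $p_\alpha=\inf\{p\geq1:\kappa(p)<\alpha\}$.
\begin{enumerate}
\item[(a)] The bound \eqref{BOUND} holds for all $p>p_\alpha$. For the noise (Z2) and $1\leq p<p_\alpha$, it fails for some uniformly elliptic H\"older continuous $\sigma$.
\item[(b)] Suppose that
\[
 \alpha\geq\min\Big\{\frac{d-2}{d+2},\ \frac{3d-3}{4d+3}\Big\}.
\]
Then $g_t\in L^q$ for all $1\leq q<q_*(\alpha)$, and $g_t$ is bounded if $\alpha>d-1$. This covers all $\alpha$ for $d=2$, all $\alpha\geq1/5$ for $d=3$, and all $\alpha\geq3/4$ in every dimension.
\end{enumerate}
\end{Corollary}

\begin{proof}
By \eqref{KAPPA}, $\kappa(p)<\alpha$ for $p>p_\alpha$ and $\kappa(p)>\alpha$ for $p<p_\alpha$. Hence (a) follows from Theorems \ref{THM:MAIN} and \ref{THM:CONVERSE}.(b), with $\chi$ small. In (b), the number $\max\{1,d/(1+\alpha)\}$ lies in the range (K2) and therefore equals $p_\alpha$. If $\alpha>d-1$, then $\kappa(1)<\alpha$.
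\end{proof}

\subsection{The case of smooth or planar coefficients}

\begin{Theorem}\label{THM:SPECIAL}
Assume (A1) and (A2), and let $\sigma$ be constant outside a compact set. Then \eqref{BOUND} holds, with a constant that also depends on $\sigma$, in each of the following cases:
\begin{enumerate}
\item[(a)] $\sigma$ is smooth and $d/p-1<\amin$;
\item[(b)] $d=2$ and $2/p-1<\amax$.
\end{enumerate}
\end{Theorem}

By Theorem \ref{THM:CONVERSE}.(a), the range of finite exponents $p'$ in (a) is optimal for equal indices, for all $d$ and $\alpha$. The range in (b) is optimal for all indices allowed by (A2). In the plane the integrability is thus decided by the \emph{larger} index alone.

\begin{Remark}
We do not prove the Kakeya maximal conjecture. For H\"older coefficients, $d\geq3$ and small $\alpha$, the critical exponent is identified only through $\kappa$. Any extension of the range in (K2) extends Corollary \ref{COR:EQUAL}.(b). For $d\geq3$ and different indices, a gap between $\amin$ and $\amax$ remains.
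\end{Remark}

\section{Main technical tool}\label{SEC:TOOL}

Assume (A1) and (A2). Put
\[
 h=1/\amax,\qquad H=1/\amin,\qquad D_s=\mathrm{diag}(s^{1/\alpha_1},\dots,s^{1/\alpha_d}).
\]
Then $D_s^{-1}Z(s)$ has the law of $Z(1)$. For $s\leq1$ we have $|D_s|=s^h$, $|D_s^{-1}|=s^{-H}$ and $\det D_s=s^\gamma$. Fix $0<\rho<(1+\chi)h-H$, with $\rho<1-H$ if $b\neq0$. Let $\eta>0$ be so small that
\begin{equation}\label{ETA}
 (1+\chi)(h-4\eta)\geq H+\rho,\qquad6(d+1)\eta\leq\rho .
\end{equation}
From now on $0<s\leq s_0$, where $s_0$ is small in terms of $\eta$ and the data.

Let $\pi$ be the law of the sum of those jumps of $Z$ on $[0,1]$ that are larger than $1$, and put $\phi=(1+|\cdot|)^{-d-1}*\pi$. This function is bounded and integrable, and
\begin{equation}\label{PHI}
 \phi(w)\geq c(1+|w|)^{-d-1},\qquad\phi(w+w')\leq(1+|w'|)^{d+1}\phi(w).
\end{equation}
The density of $Z(1)$ is the convolution of $\pi$ with a Schwartz function, so it is at most $C\phi$. For $r>0$ and $|e|=1$ define the positive operators
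\begin{align*}
 G_sf(x)&=\int_{|w|\leq s^{-3\eta}}f(x+\sigma(x)D_sw)\phi(w)dw,\\
 J_sf(x)&=\int\Sigma(de)\int_{|z|>s^{1/\alpha(e)-\eta}}f(x+z\sigma(x)e)|z|^{-1-\alpha(e)}dz,\\
 A_{e,r}f(x)&=\frac1r\int_{-r}^rf(x+z\sigma(x)e)dz .
\end{align*}
Everything will depend on the size of $J_sG_s$, which describes a large jump followed by smoothing.

\begin{Lemma}\label{LEM:SCHUR}
There is a positive integral operator $\overline G_s$ such that $G_sf(x')\leq\overline G_sf(x)$ for $f\geq0$ and $|x-x'|\leq s^H$, and
\[
 \|\overline G_s\|_{p\to p_1}\leq Cs^{-\gamma(1/p-1/p_1)},\qquad1\leq p\leq p_1\leq\infty.
\]
The kernel $K_s(x,y)$ of $G_s$ is at most $Cs^{-\gamma}$, and it vanishes unless $|D_s^{-1}\sigma(y)^{-1}(y-x)|\leq2s^{-3\eta}$.
\end{Lemma}

\begin{proof}
Let $|x-x'|\leq s^H$ and $K_s(x',y)\neq0$. The points $x,x',y$ then have mutual distances at most $Cs^{h-3\eta}$. By \eqref{ETA} and the H\"older continuity of $\sigma^{-1}$, the vectors
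\[
 D_s^{-1}\sigma(x')^{-1}(y-x'),\qquad w_1=D_s^{-1}\sigma(x)^{-1}(y-x),\qquad w_2=D_s^{-1}\sigma(y)^{-1}(y-x)
\]
differ by at most $C$. This gives the claim on the support. Together with \eqref{PHI} it also gives
\[
 K_s(x',y)\leq Cs^{-\gamma}\min\{\phi(w_1),\phi(w_2)\}.
\]
Take the right-hand side as the kernel of $\overline G_s$. Its integrals in $y$ and in $x$ are bounded, and its supremum is at most $Cs^{-\gamma}$. The norm bounds follow by interpolation.
\end{proof}

Set $a_p(r)=\sup_e\|A_{e,r}G_s\|_{p\to p}$.

\begin{Lemma}\label{LEM:NIK}
Let $1\leq p<\infty$ and $\kappa>\kappa(p)$. Then, for all $r>0$,
\[
 a_p(r)\leq C\big(1+s^{-H}r(r\wedge1)^\chi\big)^\kappa .
\]
\end{Lemma}

\begin{proof}
Let $f\geq0$, $F=\overline G_sf$, $\delta=s^H$ and $v=\sigma e$, so that $1/K\leq|v|\leq K$. Fix a small constant $r_*>0$.

Let $r\geq r_*$. By Lemma \ref{LEM:SCHUR}, $A_{e,r}G_sf(x)$ is at most $C$ times the average of $F$ over a tube with centre $x$, length $2Kr$ and radius $\delta$. A dilation gives $a_p(r)\leq C(r/\delta)^\kappa$.

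Let $r<r_*$, and let $Q$ be a cube of side $r$. Choose orthonormal coordinates $x=(x_1,x')$ in which $v$ points along the first axis at the centre of $Q$. On $Q$ we then have $v_1\geq1/(2K)$ and $|v'|\leq Cr^\chi$. With $\ell=\min\{\delta,r^{1+\chi}\}$,
\[
 A_{e,r}G_sf(x)\leq\frac{C}{r\ell^{d-1}}\int_{-r}^r\int_{|y'|\leq\ell}F\big(x+zv(x)+(0,y')\big)dy'dz,\qquad x\in Q.
\]
Pass to the variables $(x_1/r,\,x'/r^{1+\chi})$. The slope of $v$ stays bounded. The right-hand side is then at most $C$ times an average over a tube of fixed length and radius $\ell/r^{1+\chi}$, centred at the image of $x$. Only values of $F$ on a fixed dilate $CQ$ are involved. Hence
\[
 \|A_{e,r}G_sf\|_{L^p(Q)}\leq C(r^{1+\chi}/\ell)^\kappa\|F\|_{L^p(CQ)}.
\]
Sum the $p$-th powers over a tiling by such cubes and use Lemma \ref{LEM:SCHUR}.
\end{proof}

Put $r_0=s^{H/(1+\chi)}$. Lemma \ref{LEM:NIK} gives $a_p(r)\leq C$ for $r\leq r_0$. Splitting the jumps in $J_s$ according to their size, we obtain
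\begin{equation}\label{SPLIT}
 \|J_sG_s\|_{p\to p}\leq Cs^{-1+\eta\amin}+C\sum_{r_0\leq r\leq1}r^{-\amax}a_p(r)+C\sum_{r\geq1}r^{-\amin}a_p(r),
\end{equation}
where $r$ runs through the powers of $2$. The balance condition says precisely that $r_0^{-\amax}=s^{-1+\e}$ for some $\e>0$.

\section{Proof of Theorem \ref{THM:MAIN}}\label{SEC:MAIN}

\subsection{Approximation}

Fix $t>0$, and let $s\leq t\wedge s_0$. A jump $ze$ of $Z$ at time $t-u$ is called \emph{large} if $|z|>u^{1/\alpha(e)-\eta}$. The large jumps have intensity at most $Cu^{-1+\eta\amin}$, which is integrable at $u=0$. Let $\widehat Z$ be obtained from $Z$ by deleting them. By symmetry, $\widehat Z$ is a martingale on $[t-s,t]$. Put
\[
 Y_s=\widehat Z(t)-\widehat Z(t-s),\qquad T_sf(x)=\E f(x+\sigma(x)Y_s).
\]
The law of $Y_s$ does not depend on $t$.

\begin{Lemma}\label{LEM:DENSITY}
The vector $D_s^{-1}Y_s$ has a density $k_s$ with $k_s\leq C\phi$ and $|\nabla k_s|\leq C$. For every $N$,
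\begin{equation}\label{TAIL}
 \big\|k_s\1_{\{|w|\geq2s^{-2\eta}\}}\big\|_{L^q}\leq C_Ns^N,\qquad1\leq q\leq\infty.
\end{equation}
Consequently, for $f\geq0$ and $1\leq p\leq\infty$,
\begin{equation}\label{TG}
 T_sf\leq Cs^{-\gamma/p}\|f\|_{L^p},\qquad T_sf\leq CG_sf+Cs\|f\|_{L^p}.
\end{equation}
\end{Lemma}

\begin{proof}
Consider only the jumps at times $t-u$ with $u\in[s/2,s]$. They show that the L\'evy measure of $D_s^{-1}Y_s$ dominates $\frac12\nu$ on a fixed ball. Thus its characteristic function is bounded by $C\exp(-c\sum_k|\xi_k|^{\alpha_k})$, which gives $k_s$ and the gradient bound.

The event that there is no large jump in $(t-s,t]$ is independent of $Y_s$ and has probability at least $c$. On this event $Y_s=Z(t)-Z(t-s)$. Hence $k_s\leq C\phi$.

Lemma \ref{LEM:APP}.(b) gives $\P(|D_s^{-1}Y_s|>s^{-2\eta})\leq C_Ns^N$ for all $N$. This proves \eqref{TAIL} for $q=1$. Since $k_s$ is uniformly Lipschitz, the case $q=\infty$ follows, and with it all $q$. H\"older's inequality now yields \eqref{TG}.
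\end{proof}

\begin{Lemma}\label{LEM:FREEZE}
Let $\tau$ be a stopping time with values in $[t-s,t-s/2]$, and put $u=t-\tau$. Let $\Omega_\tau$ be the event that there is no large jump in $(\tau,t-s/2]$. Then, for $f\geq0$ and $1\leq p\leq\infty$,
\[
 \E\big[\1_{\Omega_\tau}T_{s/2}f(X(t-s/2))\,\big|\,\F_\tau\big]
 \leq T_uf(X(\tau))+Cs^{\rho/2}G_uf(X(\tau))+Cs\|f\|_{L^p}.
\]
\end{Lemma}

\begin{proof}
Write
\[
 x=X(\tau),\qquad x'=X(t-s/2),\qquad\xi=\widehat Z(t-s/2)-\widehat Z(\tau),\qquad x''=x+\sigma(x)\xi.
\]
On $\Omega_\tau$ the equation is driven by $\widehat Z$ during $(\tau,t-s/2]$. We claim that on $\Omega_\tau$, outside an event of conditional probability at most $C_Ns^N$,
\begin{equation}\label{GOOD}
 \sup_{\tau\leq v\leq t-s/2}|X(v)-x|\leq s^{h-2\eta},\qquad|D_s^{-1}\xi|\leq s^{-2\eta},\qquad|x'-x''|\leq Cs^{H+\rho}.
\end{equation}
The first two bounds follow from Lemma \ref{LEM:APP}.(b) and Markov's inequality. For the third, apply that lemma to the integrand
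\[
 \big(\sigma(X(v-))-\sigma(x)\big)\1_{\{|X(v-)-x|\leq s^{h-2\eta}\}}.
\]
Its integral is at most $s^{(1+\chi)h-4\eta}\leq s^{H+\rho}$ outside such an event. The drift, if present, contributes at most $Ks\leq Ks^{H+\rho}$. By \eqref{TG}, the exceptional event contributes at most $Cs\|f\|_{L^p}$ when $N$ is large.

Now assume \eqref{GOOD}. Let $k'$ and $k''$ be the densities of $x'+\sigma(x')Y_{s/2}$ and $x''+\sigma(x)Y_{s/2}$, with $x,x',x''$ held fixed. Put
\[
 B=\{x+\sigma(x)D_uw:\ |w|\leq u^{-3\eta}\}.
\]
For $y\in B$, the arguments of $k_{s/2}$ in $k'(y)$ and $k''(y)$ differ by at most
\[
 Cs^{-H}\big(|x'-x''|+|\sigma(x')-\sigma(x)|\,|y-x'|\big)\leq Cs^\rho,
\]
where we used \eqref{ETA}. The determinants of $\sigma(x')$ and $\sigma(x)$ also differ by at most $Cs^\rho$. Therefore $k'\leq k''+Cs^{\rho-\gamma}$ on $B$. By \eqref{PHI} and \eqref{ETA},
\[
 s^{-\gamma}\int_Bf\leq Cs^{-3(d+1)\eta}G_uf(x)\leq Cs^{-\rho/2}G_uf(x).
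\]
If $|w|\leq2(s/2)^{-2\eta}$, then \eqref{GOOD} and \eqref{ETA} show that $x'+\sigma(x')D_{s/2}w\in B$. So \eqref{TAIL} gives $\int_{B^c}k'f\leq Cs\|f\|_{L^p}$. Altogether,
\[
 T_{s/2}f(x')\leq\int k''f+Cs^{\rho/2}G_uf(x)+Cs\|f\|_{L^p}.
\]
The right-hand side is nonnegative, so we may drop the restriction to $\Omega_\tau$ and \eqref{GOOD} when taking expectations. Finally, $\E[\int k''f\,|\,\F_\tau]=T_uf(x)$. Indeed, given $\F_\tau$, the sum of $\xi$ and an independent copy of $Y_{s/2}$ has the law of $Y_u$.
\end{proof}

\subsection{Main technical estimate}

\begin{Proposition}\label{PROP:KEY}
Let $1\leq p<\infty$. Suppose that, for some $\eta$ satisfying \eqref{ETA} and some $\e>0$,
\begin{equation}\label{HYP}
 \|J_sG_s\|_{p\to p}\leq Cs^{-1+\e},\qquad0<s\leq s_0 .
\end{equation}
Then every solution has a density satisfying \eqref{BOUND}.
\end{Proposition}

\begin{proof}
\textit{Step 1.} Let $0\leq f\in C_c(\R^d)$. Either there is no large jump in $(t-s,t-s/2]$, or there is a last one. Hence $1=\1_{\Omega_{t-s}}+\sum_\tau\1_{\Omega_\tau}$, where $\tau$ runs through the successive times of large jumps in this interval. Apply Lemma \ref{LEM:FREEZE} to each term. In the sum over $\tau$, use \eqref{TG} and then the compensation formula. For any $1\leq\tilde p\leq\infty$ we obtain
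\begin{equation}\label{STEP}
\begin{split}
 \E T_{s/2}f(X(t-s/2))\leq{}&\E T_sf(X(t-s))+Cs^{\rho/2}\,\E G_sf(X(t-s))\\
 &+C\int_{s/2}^s\E\,J_uG_uf(X(t-u))du+Cs\|f\|_{L^{\tilde p}}.
\end{split}
\end{equation}

\textit{Step 2.} We may assume $\e\leq\min\{\rho/2,\eta\amin,1\}$. By Lemma \ref{LEM:SCHUR}, for all $\tilde p$,
\begin{equation}\label{SUP}
 \sup_xG_sf(x)\leq Cs^{-\gamma/\tilde p}\|f\|_{L^{\tilde p}},\qquad
 \sup_xJ_sG_sf(x)\leq Cs^{-1+\e-\gamma/\tilde p}\|f\|_{L^{\tilde p}}.
\end{equation}
Interpolating with \eqref{HYP} gives
\begin{equation}\label{INTERP}
 \|J_sG_s\|_{p_2\to p_1}\leq Cs^{-1+\e-\gamma(1/p_2-1/p_1)},\qquad p\leq p_2\leq p_1\leq\infty.
\end{equation}

\textit{Step 3.} Choose $\infty=p_0>p_1>\dots>p_n=p$ with $\gamma(1/p_k-1/p_{k-1})\leq\e/2$. We prove \eqref{BOUND} for $p_1,\dots,p_n$ by induction, for all $t>0$ at once.

Consider the second and third terms on the right of \eqref{STEP}, for $s\leq t/2$. If $k=1$, bound them by \eqref{SUP}. If $k>1$, use \eqref{BOUND} for $p_{k-1}$ at times in $[t/2,t]$, together with Lemma \ref{LEM:SCHUR} and \eqref{INTERP}. In both cases
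\[
 \E T_{s/2}f(X(t-s/2))\leq\E T_sf(X(t-s))+Cs^{\e/2}(1\wedge t)^{-\gamma/p_{k-1}}\|f\|_{L^{p_k}}.
\]
Sum this over $s=2^{-j}s_1$, $j\geq0$, where $s_1=\min\{t/2,s_0\}$. As $s\to0$ we have $T_sf\to f$ uniformly and $X(t-s)\to X(t)$ almost surely. Bounding $T_{s_1}f$ by \eqref{TG}, we get
\[
 \E f(X(t))\leq C(1\wedge t)^{-\gamma/p_k}\|f\|_{L^{p_k}}.
\]
Since $p_k<\infty$, duality gives a density satisfying \eqref{BOUND} for $p_k$.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{THM:MAIN}}

Choose $\kappa(p)<\kappa<\amin$ and insert Lemma \ref{LEM:NIK} into \eqref{SPLIT}. The last sum is at most $Cs^{-\kappa H}$. The middle sum has $O(\log(1/s))$ terms, each bounded by $Cr^{-\amax}(s^{-H}r^{1+\chi})^\kappa$. This is a power of $r$, so it is largest at $r=r_0$ or at $r=1$. There it equals $Cr_0^{-\amax}$ or $Cs^{-\kappa H}$. Since $\kappa H<1$, the balance condition gives \eqref{HYP}, and Proposition \ref{PROP:KEY} applies. \qed

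\section{Proof of Theorem \ref{THM:CONVERSE}}\label{SEC:CONVERSE}

Write $x=(x_1,x')\in\R\times\R^{d-1}$. All our examples have the form
\begin{equation}\label{FORM}
 \sigma(x)e_1=(1,\psi(x)),\qquad\sigma(x)e_k=e_k\quad(k\geq2),
\end{equation}
where $\psi:\R^d\to\R^{d-1}$ is continuous, $|\psi|\leq1$, and $\psi$ has compact support in $\{x_2>-1\}$. Then $|\sigma|\leq2$ and $|\sigma^{-1}|\leq2$. Let $X$ be a solution with $X(0)=-3e_2$.

\subsection{Lower bounds}

\begin{Lemma}\label{LEM:LOWER}
There are $c_0,c>0$ with the following property. Let $\delta\leq1$ and $s=c_0\delta^{\amax}\leq t$. Let $f,\underline f\geq0$ be measurable, with $\underline f(y)\leq f(\tilde y)$ whenever $|y-\tilde y|\leq\delta$. Then, for every $k$,
\[
 \E f(X(t))\geq c\int_{t-s}^t\E\int_{-6}^6\underline f\big(X(u)+z\sigma(X(u))e_k\big)dz\,du .
\]
\end{Lemma}

\begin{proof}
Enlarge the stochastic basis, and mark each jump $z\in[-6,6]$ of $Z_k$ independently with probability $(|z|/6)^{1+\alpha_k}$. The marked jumps have intensity $6^{-1-\alpha_k}dz\,du$.

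Let $\tau\in(t-s,t]$ be the time of a marked jump. Consider the event that there is no marked jump in $(\tau,t]$ and $|X(t)-X(\tau)|\leq\delta$. By Lemma \ref{LEM:APP}.(a), its conditional probability given $\F_\tau$ is at least $1/2$ if $c_0$ is small. These events are disjoint for different $\tau$, and on each of them $f(X(t))\geq\underline f(X(\tau))$. The compensation formula finishes the proof.
\end{proof}

\begin{Lemma}\label{LEM:REACH}
For each $t>0$ there is $c(t)>0$ such that
\[
 \P\big(X(u)\in B(y,\varrho)\big)\geq c(t)\varrho^{d+2},\qquad|y|\leq1,\quad\varrho\leq1,\quad u\in[t/2,t].
\]
\end{Lemma}

\begin{proof}
We may assume that $\varrho$ is small. As long as $|Z_2|\leq1$, we have $X=-3e_2+Z$. For $v\in[t/4,t]$ consider the event
\[
 \sup_{[0,v]}|Z_2|\leq1,\qquad|Z_k(v)-y_k|\leq\varrho/(4d)\quad\text{for all }k\neq2.
\]
It has probability at least $c(t)\varrho^{d-1}$, by independence and because symmetric stable densities are positive and continuous. On this event, $X(v)+ze_2\in B(y,\varrho/2)$ for all $z$ in a subinterval of $[-6,6]$ of length $\varrho/4$. Apply Lemma \ref{LEM:LOWER} at time $u$, with $k=2$, $\delta=\varrho/2$, $f=\1_{B(y,\varrho)}$ and $\underline f=\1_{B(y,\varrho/2)}$.
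\end{proof}

\subsection{Proof of part (a)}

Take a smooth $\psi$ as in \eqref{FORM} with $\psi(x)=x'/x_1$ on $U=B(e_1/2,1/8)$. For $x\in U$ we have
\[
 x+z\sigma(x)e_1=(x_1+z)(1,\psi(x)),
\]
and this point lies in $B(0,\delta)$ when $|x_1+z|\leq\delta/2$. Lemmas \ref{LEM:LOWER} and \ref{LEM:REACH} give, for small $\delta$,
\[
 \P\big(X(t)\in B(0,2\delta)\big)\geq c(t)\,\delta^{1+\amax}.
\]
The exponent $q=q_*(\amax)$ is finite and satisfies $d/q'=1+\amax$. A density in $L^q_{\mathrm{loc}}$ would make the left-hand side $o(\delta^{1+\amax})$, by H\"older's inequality. \qed

\subsection{From Nikodym configurations to direction fields}

\begin{Lemma}\label{LEM:CONFIG}
Let $0<\kappa<\kappa(p)$. For arbitrarily small $\delta>0$ there are a continuous function $F\geq0$, a map $w:\R^d\to\R^{d-1}$ and a Borel set $S$, all $\Z^d$-periodic, such that with $L=\log(1/\delta)$
\[
 |w|\leq1,\qquad\mathrm{Lip}(w)\leq CL/\delta,\qquad|[0,1]^d\setminus S|\leq C/L,\qquad\|F\|_{L^p([0,1]^d)}\leq\delta^\kappa,
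\]
and
\begin{equation}\label{LINE}
 \int_{-1}^1\inf_{|y|\leq\delta}F\big(x+z(1,w(x))+y\big)dz\geq1,\qquad x\in S.
\end{equation}
\end{Lemma}

\begin{proof}
Fix $\kappa<\kappa'<\kappa(p)$. For arbitrarily small $\delta$ with $1/\delta\in\mathbb N$ there is $f\geq0$ with $\|f\|_{L^p}=1$ and $\|\Nik_\delta f\|_{L^p}\geq c\delta^{-\kappa'}$. We make two reductions, each costing a constant factor. Since $\Nik_\delta$ is local at the unit scale, we may assume that $f$ is supported in a unit cube. After covering the sphere by finitely many caps and rotating, we may restrict the supremum in $\Nik_\delta$ to directions parallel to $(1,w)$ with $|w|\leq1$.

This restricted maximal function is at most $C\delta^{1-d}$ and is supported in a set of bounded diameter. Pigeonhole over $O(L)$ dyadic levels and boundedly many cubes. We find $\lambda>0$ and a subset $E$ of a unit lattice cube such that the maximal function exceeds $\lambda$ on $E$, and
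\[
 \lambda^p|E|\geq c\,\delta^{-\kappa'p}/L .
\]
Put $\tilde f(x)=\delta^{-d}\int_{B(x,(\sqrt d+3)\delta)}f$. This function is continuous, has compact support, and satisfies $\|\tilde f\|_{L^p}\leq C$. For each $x\in E$ there is $|w|\leq1$ with
\begin{equation}\label{LINE2}
 \int_{-1}^1\inf_{|y|\leq(\sqrt d+1)\delta}\tilde f\big(x+z(1,w)+y\big)dz
 \geq\delta^{-d}\int_{-1}^1\int_{B(x+z(1,w),2\delta)}f\ dz\geq c_1\lambda .
\end{equation}

Let $M=\lceil L/|E|\rceil$, and choose $y_1,\dots,y_M$ independently and uniformly in $[0,1]^d$. The set $E'=\bigcup_k(E+y_k+\Z^d)$ misses a part of $[0,1]^d$ of expected measure $(1-|E|)^M\leq\delta$. Fix a choice for which the missed part has measure at most $\delta$, and define
\[
 F=\frac1{c_1\lambda}\max_{k\leq M,\ j\in\Z^d}\tilde f(\,\cdot-y_k-j).
\]
For small $\delta$,
\[
 \|F\|^p_{L^p([0,1]^d)}\leq CM\lambda^{-p}\leq CL^2\delta^{\kappa'p}\leq\delta^{\kappa p}.
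\]

For each cube $Q$ of the grid $\delta\Z^d$ that meets $E'$, pick a point of $Q\cap E'$. Let $w_Q$ be the slope given by \eqref{LINE2} at this point, and make these choices periodically. Since $Q$ has diameter $\sqrt d\,\delta$, the inequality in \eqref{LINE} holds on all of $Q$ with the slope $w_Q$.

Let $Q^-$ be the concentric cube of side $(1-1/L)\delta$. Take a cutoff $0\leq\zeta_Q\leq1$ supported in $Q$, equal to $1$ on $Q^-$, with gradient at most $CL/\delta$. Then $w=\sum_Q\zeta_Qw_Q$ and $S=\bigcup_QQ^-$ have the required properties.
\end{proof}

\subsection{Concluding the proof of Theorem \ref{THM:CONVERSE}}

The field $w$ oscillates too much to be uniformly H\"older continuous. We correct this by compressing the transversal variables, which maps lines to lines.

Since $(1-\chi)\kappa(p)>\amax$, we can choose $a>\chi/(1-\chi)$ and $\kappa$ with
\[
 (1+a)\amax<\kappa<\kappa(p).
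\]
Put $\varrho_n=4^{-n}$ and $U_n=B(4\varrho_ne_2,\varrho_n)$ for $n\geq1$. The doubled balls are disjoint. Let $0\leq\zeta_n\leq1$ be smooth, supported in the doubled ball and equal to $1$ on $U_n$. Take $\delta_n,F_n,w_n,S_n$ from Lemma \ref{LEM:CONFIG}, with $L_n=\log(1/\delta_n)$, and set
\[
 \theta_n=\delta_n^a,\qquad\Theta_nx=(x_1,x'/\theta_n),\qquad\psi_n=\theta_n\,w_n\circ\Theta_n .
\]
Then $|\psi_n|\leq\theta_n$ and $\mathrm{Lip}(\psi_n)\leq CL_n/\delta_n$. So the $\chi$-H\"older seminorm of $\psi_n$ is at most $C\theta_n^{1-\chi}(L_n/\delta_n)^\chi$, which tends to $0$ as $\delta_n\to0$. Choose $\delta_n$ so small that
\begin{equation}\label{CHOICE}
 \|\zeta_n\psi_n\|_{C^\chi}\leq2^{-n},\qquad1/L_n\leq\varrho_n^{\,n},\qquad\delta_n^{\kappa-(1+a)\amax}\leq\varrho_n^{\,n}.
\end{equation}
Define $\sigma$ by \eqref{FORM} with $\psi=\sum_n\zeta_n\psi_n$. It satisfies (A2).

Fix $t>0$, and let $V_n=U_n\cap\Theta_n^{-1}S_n$. By periodicity, $|U_n\setminus V_n|\leq C/L_n$. By \eqref{KAPPA}, Theorem \ref{THM:MAIN} applies with some large finite exponent $\tilde p$. Together with Lemma \ref{LEM:REACH} it gives, for $u\in[t/2,t]$ and large $n$,
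\begin{equation}\label{MASS}
 \P(X(u)\in V_n)\geq c(t)\varrho_n^{d+2}-C(t)\varrho_n^{n/\tilde p}\geq\tfrac12c(t)\varrho_n^{d+2}.
\end{equation}

Let $f_n=(F_n\circ\Theta_n)\1_{B(0,5)}$. By periodicity, $\|f_n\|_{L^p}\leq C\delta_n^\kappa$. For $x\in V_n$ we have
\[
 \Theta_n\big(x+z\sigma(x)e_1\big)=\Theta_nx+z\big(1,w_n(\Theta_nx)\big),
\]
and $\Theta_n$ maps $B(0,\theta_n\delta_n)$ into $B(0,\delta_n)$. Hence \eqref{LINE} shows that
\[
 \int_{-1}^1\inf_{|y|\leq\theta_n\delta_n}f_n\big(x+z\sigma(x)e_1+y\big)dz\geq1,\qquad x\in V_n.
\]
Apply Lemma \ref{LEM:LOWER} with $k=1$ and $\delta=\theta_n\delta_n$. By \eqref{MASS} and \eqref{CHOICE},
\[
 \frac{\E f_n(X(t))}{\|f_n\|_{L^p}}\geq c(t)\,\varrho_n^{d+2}\,\delta_n^{(1+a)\amax-\kappa}\longrightarrow\infty .
\]
So the law of $X(t)$ has no density in $L^{p'}(B(0,5))$. This proves part (b). \qed

\section{Proof of Theorem \ref{THM:SPECIAL}}\label{SEC:PROOFSPECIAL}

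We verify \eqref{HYP} by improving Lemma \ref{LEM:NIK}. It suffices to treat $p\leq d$, since larger $p$ follow by interpolating \eqref{BOUND} with $\|g_t\|_{L^1}=1$. Let $B$ be a ball outside which $\sigma$ is constant. For $x\notin B$, the operator $A_{e,r}$ agrees with a convolution of norm at most $2$. Only the norm over $B$ therefore needs attention. We write $v=\sigma e$, and all bounds are uniform in $e$.

\subsection{Smooth coefficients}

The argument uses polynomial approximation and B\'ezout's theorem; compare the use of algebraic methods in \cite{KaR}.

For $|z|$ below a small constant $r_*$, the maps $x\mapsto x+zv(x)$ are uniformly bi-Lipschitz. Hence $a_p(r)\leq C$ for $r\leq r_*$.

Let $r\geq r_*$, $\delta=s^H$, $p_1>d$ and $N\in\mathbb N$. Cover $B$ by at most $C(r/\delta)^{d/N}$ cubes $Q$ of side $c(\delta/r)^{1/N}$. On each cube some coordinate $v_j$ is bounded away from zero. The Taylor polynomial $P$ of $v/v_j$ of degree less than $N$ satisfies $P_j=1$ and $|v/v_j-P|\leq\delta/(Kr)$ on $Q$. For $f\geq0$ and $F=\overline G_sf$, Lemma \ref{LEM:SCHUR} gives
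\[
 A_{e,r}G_sf(x)\leq\frac Cr\int_{|z|\leq Kr}F(x+zP(x))dz,\qquad x\in Q.
\]
Put $\Delta_z(x)=\det(I+zDP(x))$. The matrix $DP$ has a zero row, so $\Delta_z(x)=\prod_{k=1}^{d-1}(1+z\lambda_k)$ with $\lambda_k=\lambda_k(x)\in\mathbb C$. For $0<\beta<1$,
\[
 \frac1r\int_{|z|\leq Kr}|1+z\lambda|^{-\beta}dz\leq C_\beta,\qquad\lambda\in\mathbb C,\ r>0 .
\]
Indeed, this is clear for $Kr|\lambda|\leq1/2$, and otherwise we use $|1+z\lambda|\geq|\lambda|\,|z+\mathrm{Re}(1/\lambda)|$. Since $(d-1)/(p_1-1)<1$, H\"older's inequality gives
\[
 \frac1r\int_{|z|\leq Kr}|\Delta_z(x)|^{-1/(p_1-1)}dz\leq C.
\]
A second application of H\"older's inequality yields
\[
 \big(A_{e,r}G_sf(x)\big)^{p_1}\leq\frac Cr\int_{|z|\leq Kr}F(x+zP(x))^{p_1}|\Delta_z(x)|dz .
\]
By B\'ezout's theorem, each point has at most $N^d$ nondegenerate preimages under $x\mapsto x+zP(x)$. By the area formula, the integral of the right-hand side over $Q$ is thus at most $C\|F\|_{L^{p_1}}^{p_1}$. Summing over the cubes gives $a_{p_1}(r)\leq C(r/\delta)^{d/N}$.

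We interpolate this with Lemma \ref{LEM:NIK} for $p=1$, taking $N$ large and $p_1$ close to $d$. For $1\leq p\leq d$ and every $\kappa>d/p-1$ we obtain $a_p(r)\leq C(r/\delta)^\kappa$ for $r\geq r_*$. With $\kappa<\amin$, the two sums in \eqref{SPLIT} are at most $Cr_0^{-\amax}+Cs^{-\kappa H}$. This gives \eqref{HYP} and proves part (a). \qed

\subsection{The plane}

Let $d=2$ and $r\geq r_0$. We first estimate $a_1(r)$. By Lemma \ref{LEM:SCHUR}, $K_s(\cdot,y)\leq Cs^{-h-H}\1_\Pi$, where $\Pi$ is a rectangle centred at $y$ with half-sides
\[
 \ell_1=Cs^{h-3\eta},\qquad\ell_2=Cs^{H-3\eta}.
\]
By \eqref{ETA} we have $\ell_1\leq r$. Use orthonormal coordinates in which $\Pi=[-\ell_1,\ell_1]\times[-\ell_2,\ell_2]$.

The set $\{|z|\leq r:\ x+zv(x)\in\Pi\}$ is empty unless $|x|\leq Cr$. Its measure is always at most $C\ell_1$. If it is nonempty and $|x_2|\geq2\ell_2$, then $|v_2(x)|\geq|x_2|/(2r)$. In all cases its measure is therefore at most $C\min\{\ell_1,\ell_2r/|x_2|\}$. We integrate over $x\in B$ with $|x|\leq Cr$, a set of diameter at most $C(r\wedge1)$, and find
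\[
 \int_BA_{e,r}K_s(\cdot,y)(x)dx\leq Cs^{-h-H}(r\wedge1)\,\ell_2\log(1/s).
\]
Hence $a_1(r)\leq C(r\wedge1)s^{-h-4\eta}$.

By (K2) we have $\kappa(2)=0$. Lemma \ref{LEM:NIK} thus gives $a_2(r)\leq C_\e((1+r)/s)^\e$ for all $\e>0$. For $1\leq p\leq2$ and $\kappa=2/p-1$, interpolation yields
\[
 a_p(r)\leq C_\e\big((r\wedge1)s^{-h}\big)^\kappa s^{-4\eta-\e}(1+r)^\e .
\]
If $\kappa<\amax$ and $\e<\amin$, the two sums in \eqref{SPLIT} are at most
\[
 Cs^{-4\eta-\e}\Big(s^{-1}\big(s^h/r_0\big)^{\amax-\kappa}+s^{-\kappa h}\Big).
\]
Here $\kappa h<1$, and $s^h/r_0$ is a positive power of $s$ that does not depend on $\eta$. Taking $\eta$ and $\e$ small gives \eqref{HYP}, which proves part (b). \qed

\section{Appendix}

\begin{Lemma}\label{LEM:APP}
Let $Z$ satisfy (A1). Let $\Phi$ be a predictable matrix-valued process with $|\Phi|\leq1$, and let $\tau$ be a bounded stopping time.
\begin{enumerate}
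\item[(a)] For $0<\delta\leq1$ and $s>0$,
\[
 \P\Big(\sup_{u\leq s}\Big|\int_\tau^{\tau+u}\Phi\,dZ\Big|>\delta\ \Big|\ \F_\tau\Big)\leq Cs\delta^{-\amax}.
\]
\item[(b)] Let $\widehat Z$ be as in Section \ref{SEC:MAIN}, let $s\leq t\wedge1$, and suppose that $\tau\in[t-s,t]$. For a block $I_j$ of index $\alpha$ and $n\geq2$,
\[
 \E\Big[\sup_{\tau\leq v\leq t}\Big|\int_\tau^v\Phi\,d\widehat Z_{I_j}\Big|^n\ \Big|\ \F_\tau\Big]\leq C_ns^{n(1/\alpha-\eta)}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) A jump larger than $\delta$ occurs in $(\tau,\tau+s]$ with conditional probability at most $Cs\delta^{-\amax}$. By symmetry, the remaining jumps form a martingale. Its integral has variance at most $Cs\delta^{2-\amax}$, and Doob's inequality applies.

(b) On $(t-s,t]$ the jumps of $\widehat Z_{I_j}$ are bounded by $R=s^{1/\alpha-\eta}$. Kunita's first inequality \cite[Theorem 4.4.23]{A09} bounds the expectation by
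\[
 C_n\big((sR^{2-\alpha})^{n/2}+sR^{n-\alpha}\big).
\]
This is at most $C_nR^n$, because $sR^{-\alpha}\leq1$.
\end{proof}

\end{document}
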